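\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\temp}{\mathrm{temp}}

\title[Effective quantum ergodicity on buildings]{Effective quantum ergodicity on Bruhat--Tits buildings of arbitrary type in the Benjamini--Schramm limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
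Let $G$ be a simple adjoint group of rank $r\geq 2$ over a non-archimedean local field, and let $Y=\Gamma\backslash G/K$ with $\Gamma$ any torsion-free lattice. We show that the quantum variance of every orthonormal basis of eigenfunctions of the spherical Hecke algebra, averaged over the entire spectrum, is $O((\log\log|Y|)^{-r})$ for bounded test functions orthogonal to the non-trivial colorings. General bounded test functions obey the same bound with a possibly smaller positive exponent. For these groups quantum ergodicity was known only in the case of $\PGL(3,F)$, away from an exceptional locus and with no rate in terms of $|Y|$.

The proof has two parts. One is a quantum mixing estimate whose main term has optimal dependence on the injectivity radius. The other is an effective form of Benjamini--Schramm convergence: most points of $Y$ have injectivity radius at least a constant times $\log\log|Y|$. The first part also yields quantum ergodicity for locally symmetric spaces of every type, including $E_6$, $E_8$, $F_4$ and $G_2$.
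\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Quantum ergodicity for large eigenvalues}
An $L^2$-normalized Laplace eigenfunction $\psi$ on a closed manifold defines a probability measure $|\psi|^2\,d\!\vol$. When the geodesic flow is ergodic, the theorem of Snirelman, Zelditch and Colin de Verdi\`ere \cite{Sni74,Zel87,CdV85} says that these measures equidistribute along almost all of any eigenbasis. One proves this by showing that the \emph{quantum variance}, the mean square deviation of $\langle\psi_j,a\psi_j\rangle$ from the average of the test function $a$, tends to zero.

\subsection{Quantum ergodicity for large spaces}
One may instead keep the eigenvalue bounded and let the space grow. A sequence of quotients of a fixed space \emph{Benjamini--Schramm converges} to it if the injectivity radius at a random point tends to infinity in probability. Anantharaman and Le Masson \cite{ALM15} showed that the quantum variance tends to zero along such sequences of regular graphs, given a uniform spectral gap. A second proof \cite{BLML16}, based on a wave propagator, was carried over to hyperbolic surfaces \cite{LMS17} and to locally symmetric spaces of rank one \cite{ABLM18}.

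\subsection{Earlier results in higher rank}
In higher rank one considers joint eigenfunctions of all invariant operators. Brumley and Matz \cite{BM23} began this study with $\operatorname{SL}(d,\mathbb R)$. Brumley, Marshall, Matz and Peterson \cite{BMMP26} repaired a gap in that work and treated symmetric spaces with a factor of type $A_n$, $B_n$, $C_n$, $D_n$ or $E_7$, for spectral parameters off finitely many hyperplanes. Their estimate for intersections of spherical shells rests on a property of root systems which fails in the other types.

Over a non-archimedean local field $F$ the invariant operators form the spherical Hecke algebra $H(G,K)$. We know of one result in higher rank. The terminology is recalled in Section \ref{sec:prelim}.

\begin{theorem}[Peterson \cite{Pet23}]\label{thm:peterson}
Let $G=\PGL(3,F)$ and $K=\PGL(3,\mathcal O)$. Let $Y_n=\Gamma_n\backslash G/K$ for torsion-free lattices $\Gamma_n$, with $|Y_n|\to\infty$, and choose orthonormal eigenbases $\{\psi_j^{(n)}\}$ with spectral parameters $\nu_j^{(n)}$. Let $\Theta$ be a set of tempered parameters of positive Plancherel measure, with null boundary, whose closure avoids a certain locus $\Xi$ of codimension one. If $\|a_n\|_\infty\le1$ and $a_n$ is orthogonal to the non-trivial coloring eigenfunctions, then
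\begin{equation}\label{eq:peterson}
\frac1{\#\{j:\nu_j^{(n)}\in\Theta\}}\sum_{\nu_j^{(n)}\in\Theta}\Big|\langle\psi_j^{(n)},a_n\psi_j^{(n)}\rangle-\frac1{|Y_n|}\sum_{y\in Y_n}a_n(y)\Big|^2\longrightarrow0 .
\end{equation}
\end{theorem}

The proof uses the geometry of $\tilde A_2$ buildings. It gives no rate in terms of $|Y_n|$, since Benjamini--Schramm convergence is supplied by a compactness argument of Gelander and Levit \cite{GL18}.

\subsection{Main result: effective quantum ergodicity for all simple groups of higher rank}
Let $F$ be a non-archimedean local field of any characteristic. Let $G$ be the group of $F$-points of a connected absolutely simple adjoint group of $F$-rank $r\ge2$. Let $K$ be the stabilizer of a special vertex of its building, chosen among the special vertices to lie in as many chambers as possible. For split groups any special vertex will do, so $\PGL(d,F)$ and $\PGL(d,\mathcal O)$ with $d\geq3$ are an example.

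Throughout, $\Gamma<G$ is a torsion-free lattice, $Y=\Gamma\backslash G/K$, and $\{\psi_j\}$ is any orthonormal basis of $\ell^2(Y)$ consisting of eigenfunctions of $H(G,K)$, with spectral parameters $\nu_j$. Unless stated otherwise, constants depend only on $G$ and $K$.

\begin{theorem}\label{thm:main}
There is a constant $C$ with the following property. If $|Y|\ge3$, $\|a\|_\infty\le1$, and $a$ is orthogonal to the non-trivial coloring eigenfunctions, then
\begin{equation}\label{eq:main}
\frac1{|Y|}\sum_{j=1}^{|Y|}\Big|\langle\psi_j,a\psi_j\rangle-\frac1{|Y|}\sum_{y\in Y}a(y)\Big|^2\le\frac{C}{(\log\log|Y|)^{r}} .
\end{equation}
Without the orthogonality assumption, \eqref{eq:main} holds with $r$ replaced by the integer $r_0\geq1$ of Section \ref{sec:coloring}. For $\PGL(d,F)$ with $d$ prime we have $r_0=r=d-1$.
\end{theorem}

\begin{corollary}\label{cor:window}
For every $G$ as above, \eqref{eq:peterson} holds whenever $|Y_n|\to\infty$, $\|a_n\|_\infty\le1$, and $\Theta$ has non-empty interior in the tempered spectrum.
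\end{corollary}

In particular the locus $\Xi$ can be removed, as Peterson expected, and so can the condition on colorings.

Theorem \ref{thm:main} combines two estimates. Let $Y_{\le R}$ be the set of points of $Y$ whose lifts are moved a distance at most $R$ by some non-trivial element of $\Gamma$. Spectral parameters are Weyl orbits of homomorphisms $\Lambda\to\C^\times$, where $\Lambda\cong\mathbb Z^r$ is a Euclidean lattice. For a unitary character $\xi$ of $\Lambda$, call a pair $(s,t)$ of such homomorphisms \emph{$(\xi,R)$-close} if $t=s\xi e^{\varepsilon}$ for a homomorphism $\varepsilon:\Lambda\to\C$ with $|\varepsilon(\lambda)|\le|\lambda|/R$. Let $J(\xi,R)$ be the set of $(j,l)$ such that $\nu_j,\nu_l$ have $(\xi,R)$-close representatives. Note that $J(1,R)$ contains the diagonal.

\begin{theorem}\label{thm:variance}
If $a$ is orthogonal to all coloring eigenfunctions, constants included, then for all $R\ge1$ and all $\xi$,
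\begin{equation}\label{eq:variance}
\sum_{(j,l)\in J(\xi,R)}|\langle\psi_j,a\psi_l\rangle|^2\le C\Big(\frac{\|a\|_2^2}{R^{r}}+\sum_{y\in Y_{\le R}}|a(y)|^2\Big).
\end{equation}
The exponent is optimal: there is $c>0$ such that, if $\xi=1$ and $|Y|$ is large in terms of $R$, the left side is at least $cR^{-r}|Y|$ for some such $a$ with $\|a\|_\infty\le1$.
\end{theorem}

\begin{theorem}\label{thm:bs}
There are $C,c>0$ such that, for $|Y|\ge2$ and all $R\geq 0$,
\[
\frac{|Y_{\le R}|}{|Y|}\le\frac{Ce^{CR}}{(\log|Y|)^{c}} .
\]
\end{theorem}

\begin{remark}
The counterpart of \eqref{eq:variance} in \cite{Pet23} concerns the diagonal over a set avoiding $\Xi$. It has $R^{-1}$ where we have $R^{-2}$, and its second term carries a factor exponential in $R$. The proof of \eqref{eq:variance} also works over $\mathbb R$. In Section \ref{sec:real} we use it to remove both the restriction on the root system and the exceptional hyperplanes from the main theorem of \cite{BMMP26}.
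\end{remark}

\begin{remark}
Theorem \ref{thm:bs} makes the convergence theorem of \cite{GL18} effective for torsion-free lattices in simple groups. For real groups, Gekhtman, Machado, Solan and Yifrach \cite{GMSY26} recently obtained the rate $(\log^*\vol)^{-1/8}$ for fixed $R$, where $\log^*$ is the inverse of the tower function. Our bound has the same shape as that of Ab\'ert, Glasner and Vir\'ag for Ramanujan graphs \cite{AGV16}.
\end{remark}

\begin{remark}
If the injectivity radius of $Y$ is at least a constant times $\log|Y|$, as it is in a principal congruence tower, then Theorem \ref{thm:variance} gives \eqref{eq:main} with $(\log|Y|)^{-r}$. We have not proved this for all lattices, and we do not claim that \eqref{eq:main} is sharp. The optimality in Theorem \ref{thm:variance} refers to the whole sum over $J(1,R)$.
\end{remark}

\begin{remark}
We prove Theorem \ref{thm:variance} by a trace computation in which no intersections of balls occur. Trace identities were used for quantum mixing on Schreier graphs by Bordenave, Letrouit and Sabri \cite{BLS26}. Our spectral bound uses a symmetrization like the one behind the amplifier of Silberman and Venkatesh \cite{SV19}.

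The proof of Theorem \ref{thm:bs} is modeled on Margulis's proof of the normal subgroup theorem \cite[Ch.~IV]{Mar91}. From there we take the contraction along a wall and the play between amenability and property (T). Martingales appear in the versions of that proof for buildings \cite{BFL23,LW26}, and finite averages replace limits in \cite{GMSY26}. Our rate comes from working inside one apartment, where a square function estimate keeps all losses polynomial.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

\subsection{Structure of $G$}
For the facts in this subsection see \cite{BT72,Tit79,Car79}. Let $o$ be the vertex fixed by $K$ and put $|g|=d(o,go)$. Normalize Haar measure by $\vol(K)=1$. Then $\vol\{|g|\le R\}\le Ce^{CR}$. Since $\Gamma$ acts freely on $G/K$, the set $Y$ is finite and $L^2(\Gamma\backslash G)^K=\ell^2(Y)$. We write $\rho$ for right translation.

Let $S$ be a maximal split torus whose apartment contains $o$, let $Z$ be its centralizer, and put $Z_0=Z\cap K$ and $\Lambda=Z/Z_0\cong\mathbb Z^r$. For $\lambda\in\Lambda$ choose a representative $z_\lambda$, and put $|\lambda|=|z_\lambda|$ and
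\[
N_\lambda=\vol(Kz_\lambda K)=[K:K\cap z_\lambda Kz_\lambda^{-1}].
\]
Let $ZU$ and $\bar P=Z\bar U$ be opposite minimal parabolic subgroups, and let $\Delta$ be the set of simple roots of $U$. We view roots as homomorphisms $\Lambda\to\mathbb Q$, so that $\alpha(\lambda)$ is the valuation of $\alpha(z)$ when $z\in S$ represents $\lambda$. Put
\[
\dep(\lambda)=\min_{\alpha\in\Delta}\alpha(\lambda),\qquad\Lambda^+=\{\lambda:\dep(\lambda)\ge0\}.
\]

The subgroup $G^+$ generated by $U$ and $\bar U$ is closed and normal, and $G/G^+$ is compact and abelian \cite[I.2.3]{Mar91}. The normalizer $\mathcal N$ of $S$ in $K$ is generated by $Z_0$ and lifts $s_\alpha\in G^+\cap K$ of the simple reflections, and $\mathcal N/Z_0$ is the Weyl group $W$. We have
\begin{gather}
G=\bigsqcup_{\lambda\in\Lambda^+}Kz_\lambda K=K\bar P,\qquad K=(U\cap K)(\bar U\cap K)\mathcal N,\label{eq:decomp}\\
z_\lambda(U\cap K)z_\lambda^{-1}\subset K,\qquad z_\lambda^{-1}(\bar P\cap K)z_\lambda\subset K\qquad(\lambda\in\Lambda^+).\label{eq:dominant}
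\end{gather}
Also $|z|\le|z\bar n|$ for $z\in Z$ and $\bar n\in\bar U$, because retractions onto an apartment do not increase distances. Let $K_j=\bigcap_{|g|\le j}gKg^{-1}$, an open normal subgroup of $K$.

\begin{lemma}\label{lem:contract}
There is $C_1$ such that $z_\eta nz_\eta^{-1}\in K_j$ whenever $n\in U$ and $\dep(\eta)\ge C_1(1+|n|+j)$. The same holds for $z_\eta^{-1}nz_\eta$ when $n\in\bar U$.
\end{lemma}

\begin{proof}
Fix a faithful representation in which $S$ is diagonal, and let $\|\cdot\|$ be the largest absolute value of a matrix entry. By the Cartan decomposition $\|g^{\pm1}\|\le e^{C(1+|g|)}$. As $K$ is open, $K_j$ contains every $g\in G$ with $\|g-1\|\le e^{-C'(1+j)}$. Conjugation by $S$ multiplies each non-zero entry of $n-1$, for $n\in U$, by a character which is a non-empty sum of positive roots. Since $Z/S$ is compact, this gives
\[
\|z_\eta nz_\eta^{-1}-1\|\le Cq^{-\dep(\eta)}\|n-1\|\qquad(\eta\in\Lambda^+),
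\]
where $q$ is the order of the residue field. The case of $\bar U$ is symmetric.
\end{proof}

\subsection{Representation theory}\label{sec:rep}
Regard elements of $\C[\Lambda]$ as Laurent polynomials on $\Hom(\Lambda,\C^\times)$. The \emph{degree} of such a polynomial is the largest $|\lambda|$ occurring in it. Let $\hat\Lambda$ be the compact torus of unitary characters, with its Haar probability measure. Put $\Omega=\Hom(\Lambda,\C^\times)/W$. The \emph{tempered spectrum} is $\Omega_\temp=\hat\Lambda/W$. Write $f^*(g)=\overline{f(g^{-1})}$. We use four known results.

\smallskip\noindent\textbf{(S)} The Satake transform $f\mapsto\hat f$ is an isomorphism $H(G,K)\to\C[\Lambda]^W$, triangular for the dominance order \cite[\S4.2]{Car79}. In particular, if $\hat f$ has degree at most $R$ then $f$ is supported in $\{|g|\le R\}$. The parameter $\nu_j\in\Omega$ is defined by $\rho(f)\psi_j=\hat f(\nu_j)\psi_j$.

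\smallskip\noindent\textbf{(P)} We have $f(1)=\int_{\hat\Lambda}\hat f\,d\mu$, where the Plancherel measure $\mu$ has a bounded density which is positive almost everywhere \cite[Ch.~V]{Mac71}, \cite{Par06}. Hence $\|f\|_2\le C\|\hat f\|_{L^2(\hat\Lambda)}$. Our choice of $o$ matters only here: it excludes the ``exceptional case'' of these references.

\smallskip\noindent\textbf{(H)} Let $\varphi_0$ be Harish-Chandra's spherical function. Then $|f^**f|\le\|f\|_2^2\,\varphi_0$ for $f\in H(G,K)$ \cite{CHH88}, and $\int_G\varphi_0(g)^2(1+|g|)^{-d}\,dg<\infty$ for large $d$ \cite[Lemme II.1.5]{Wal03}.

\smallskip\noindent\textbf{(T)} There are $C,\kappa>0$ such that, for every unitary representation $\pi$ of $G$ and every $K$-finite vector $v$ orthogonal to the $G^+$-invariant vectors,
\[
|\langle v,\pi(g)v\rangle|\le C\dim\big(\operatorname{span}\pi(K)v\big)\,e^{-\kappa|g|}\|v\|^2 .
\]
This is the quantitative form of property (T); see \cite[Ch.~5]{GN10} together with \cite{CHH88}, and also \cite{Oh02}.

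\subsection{Colorings}\label{sec:coloring}
Put $G^0=G^+K$. By \eqref{eq:decomp} we have $G^0=G^+Z_0$, and $G/G^0$ is a finite abelian group. The \emph{coloring eigenfunctions} are the characters of $G/G^0$ trivial on $\Gamma$, viewed as functions on $Y$. They span the $G^+$-invariant vectors in $\ell^2(Y)$. Let $a^\col$ be the orthogonal projection of $a$ to their span. It is a conditional expectation, so $\|a^\col\|_\infty\le\|a\|_\infty$. Since $G^+$ is normal, $a-a^\col$ is orthogonal to all $G^+$-invariant vectors in $L^2(\Gamma\backslash G)$.

A character $\chi\ne1$ of $G/G^0$ induces a non-trivial $W$-invariant character of $\Lambda$. If $\chi$ is trivial on $\Gamma$, then $\chi\psi_j$ is an eigenfunction with parameter $\chi\nu_j$. Let $r_0$ be the least rank of $w-1$ on $\Lambda$, among those $w\in W$ for which $ws=\chi s$ for some $s\in\Hom(\Lambda,\C^\times)$ and some character $\chi\neq1$ of $G/G^0$. If there is no such $w$, put $r_0=r$. Since $w\ne1$, we have $r_0\ge1$.

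For $\PGL(d,F)$ with $d$ prime, $ws=\chi s$ says that $w$ multiplies the $d$ Satake parameters by a primitive $d$th root of unity. Then $w$ is a $d$-cycle, so $r_0=d-1$.

\section{Outline of the proof of Theorem \ref{thm:main}}

\subsection{Notation}
We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $G$ and $K$. Inner products are linear in the second variable. Let $\Lambda^0=(Z\cap G^0)/Z_0$, a $W$-stable subgroup of finite index in $\Lambda$.

\subsection{Ancillary propositions}
The first proposition detects close pairs of spectral parameters. It applies equally to singular and to non-tempered parameters.

\begin{proposition}[Spectral Bound; proof in Section \ref{sec:spectral}]\label{prop:spectral}
Let $R\ge1$ and $\xi\in\hat\Lambda$. There is a family of $O(R^r)$ pairs $(P,P')$ of elements of $\C[\Lambda]^W$ such that
\[
\sum_{(P,P')}|P(s)|^2|P'(t)|^2\gtrsim1\qquad\text{for all $(\xi,R)$-close pairs }(s,t).
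\]
Each of these polynomials has degree at most $R/4$, is $O(1)$ on $\hat\Lambda$, and has norm $O(R^{-r/2})$ in $L^2(\hat\Lambda)$.
\end{proposition}

\begin{proposition}[Parameters Fixed by a Coloring; proof in Section \ref{sec:spectral}]\label{prop:color}
For each character $\chi\ne1$ of $G/G^0$ and each $R\ge1$,
\[
\#\{j:\chi\nu_j=\nu_j\}\lesssim R^{-r_0}|Y|+|Y_{\le R}| .
\]
\end{proposition}

The next proposition takes the place of the geometric bounds in \cite{Pet23,BMMP26}. Its constant does not depend on $R$.

\begin{proposition}[Hilbert--Schmidt Bound; proof in Section \ref{sec:trace}]\label{prop:trace}
Let $f,f'\in H(G,K)$ be supported in $\{|g|\le R/4\}$, and let $b\in\ell^2(Y)$ vanish on $Y_{\le R}$. Then
\[
\|\rho(f)\,b\,\rho(f')\|_{\mathrm{HS}}^2\lesssim\|f\|_2^2\,\|f'\|_2^2\,\|b\|_2^2+\|f^**f\|_2\,\|f'^**f'\|_2\,\|b^\col\|_2^2 .
\]
\end{proposition}

The last proposition says that two given vertices of a random apartment seldom have the same image in the quotient.

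\begin{proposition}[Loops in Apartments Are Rare; proof in Section \ref{sec:loops}]\label{prop:loops}
Suppose $\Gamma<G^0$, and put $X^0=\Gamma\backslash G^0$ and $Y^0=X^0/K$. For $0\ne\lambda\in\Lambda^0$, let $p(\lambda)$ be the probability that a random $x\in X^0$ satisfies $xz_\lambda K=xK$. Then, for a constant $c>0$,
\[
p(\lambda)\lesssim(1+|\lambda|)N_\lambda\,\big(\log(2|Y^0|)\big)^{-c}.
\]
\end{proposition}

\subsection{Proof of Theorem \ref{thm:bs}}
Suppose first that $\Gamma<G^0$, and let $y=\Gamma gK\in Y^0\cap Y_{\le R}$. As $\Gamma$ acts freely on $G/K$, some $\gamma\in\Gamma$ satisfies $\gamma gK=gkz_\lambda K$ with $k\in K$, $\lambda\in\Lambda^0$ and $0<|\lambda|\le R$. Then $xz_\lambda K=xK$ for all $x\in\Gamma gk(K\cap z_\lambda Kz_\lambda^{-1})$. These $x$ make up a fraction $1/N_\lambda$ of the fiber over $y$. So Proposition \ref{prop:loops} gives
\begin{equation}\label{eq:thin0}
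\frac{|Y^0\cap Y_{\le R}|}{|Y^0|}\le\sum_{\lambda\in\Lambda^0,\ 0<|\lambda|\le R}N_\lambda\,p(\lambda)\lesssim e^{CR}\big(\log(2|Y^0|)\big)^{-c}.
\end{equation}

In general put $\iota=[G:G^0]$, $\Gamma^0=\Gamma\cap G^0$ and $\tilde Y=\Gamma^0\backslash G/K$. The fibers of $\tilde Y\to Y$ all have the same size. If $1\neq\gamma\in\Gamma$ then $1\ne\gamma^\iota\in\Gamma^0$, so the preimage of $Y_{\le R}$ lies in $\tilde Y_{\le\iota R}$. Finally $\tilde Y$ is the disjoint union of $\iota$ pieces
\[
\Gamma^0\backslash gG^0/K\cong(g^{-1}\Gamma^0g)\backslash G^0/K,
\]
of equal cardinality at least $|Y|/\iota$. Apply \eqref{eq:thin0} to each piece. \qed

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:pfmain}
We first prove \eqref{eq:variance}. Denote its left side by $Q(a)$. Then $Q^{1/2}$ is a seminorm. Moreover $Q(b)\le\|b\|_2^2$ for every $b$, since $\|b\|_2$ is the Hilbert--Schmidt norm of multiplication by $b$.

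Write $a=b+b'$, where $b'=a\mathbf 1_{Y_{\le R}}$. As $a^\col=0$, we have $\|b^\col\|_2\le\|b'\|_2$. Let $(f,f')$ run over the inverse Satake transforms of the pairs in Proposition \ref{prop:spectral}. By (S) these functions are supported in $\{|g|\le R/4\}$. By (P), all of $f$, $f'$, $f^**f$ and $f'^**f'$ have $L^2$-norm $O(R^{-r/2})$. The matrix entries of $\rho(f)b\rho(f')$ are $\hat f(\nu_j)\hat f'(\nu_l)\langle\psi_j,b\psi_l\rangle$. Hence Proposition \ref{prop:trace} gives
\begin{equation}\label{eq:assemble}
Q(b)\lesssim\sum_{(f,f')}\|\rho(f)b\rho(f')\|_{\mathrm{HS}}^2\lesssim R^r\big(R^{-2r}\|a\|_2^2+R^{-r}\|b'\|_2^2\big).
\end{equation}
Together with $Q(b')\le\|b'\|_2^2$ this proves \eqref{eq:variance}.

Now let $a$ be any function with $\|a\|_\infty\le1$. We may assume that $|Y|$ is large. Take $R=c'\log\log|Y|$, with $c'>0$ so small that Theorem \ref{thm:bs} gives
\[
|Y_{\le R}|/|Y|\lesssim(\log|Y|)^{-c/2}\lesssim R^{-r}.
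\]
Applying \eqref{eq:variance} with $\xi=1$ to $a-a^\col$, we get
\[
\sum_j|\langle\psi_j,(a-a^\col)\psi_j\rangle|^2\lesssim R^{-r}|Y| .
\]
If $a$ is orthogonal to the non-trivial coloring eigenfunctions, then $a^\col$ is the mean of $a$, and this is \eqref{eq:main}. In general $a^\col$ differs from the mean by $\sum_{\chi\ne1}\beta_\chi\chi$ with $|\beta_\chi|\le1$. The number $\langle\psi_j,\chi\psi_j\rangle$ is bounded by $1$ and vanishes unless $\chi\nu_j=\nu_j$. By Proposition \ref{prop:color} these terms contribute $O(R^{-r_0}|Y|)$. \qed

\subsection{Spectral windows and optimality}
All $\nu_j$ lie in the compact set $\Omega^+$ of those $\nu\in\Omega$ with $|\hat f(\nu)|\le\|f\|_1$ and $\widehat{f^*}(\nu)=\overline{\hat f(\nu)}$ for all $f$. The functions $\hat f$ are dense in $C(\Omega^+)$ by the Stone--Weierstrass theorem. If $f$ is supported in $\{|g|\le R\}$, the diagonal entries of $\rho(f)$ are bounded by $\|f\|_1$ and equal $f(1)$ off $Y_{\le R}$. So Theorem \ref{thm:bs} and (P) give
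\begin{equation}\label{eq:weak}
\frac1{|Y|}\sum_j\delta_{\nu_j}\longrightarrow\mu\quad\text{weakly on $\Omega^+$ as }|Y|\to\infty .
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:window}]
The interior of $\Theta$ contains the class of some $s_0\in\hat\Lambda$ with trivial stabilizer in $W$. A representative $s$ of a point of $\Omega^+$ satisfies $\bar s^{-1}=ws$ for some $w\in W$. If $s$ is near $s_0$ this forces $w=1$, so $s$ is unitary. Thus $\Theta$ contains an open subset of $\Omega^+$ of positive Plancherel measure. By \eqref{eq:weak} it contains a proportion of the $\nu_j^{(n)}$ which is bounded below for large $n$. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of optimality in Theorem \ref{thm:variance}]
Cover $\Omega_\temp$ by $O(R^r)$ open subsets of $\Omega$, in each of which any two points have $(1,R)$-close representatives. By \eqref{eq:weak}, for large $Y$ we obtain $O(R^r)$ disjoint sets $I$ of indices with $I\times I\subset J(1,R)$ and $\sum|I|\ge|Y|/2$. Let the values of $b$ be independent uniform random signs. By the Cauchy--Schwarz inequality,
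\[
\mathbb E\,Q(b)\ge\sum_I\sum_{y\in Y}\Big(\sum_{j\in I}|\psi_j(y)|^2\Big)^2\ge\sum_I\frac{|I|^2}{|Y|}\gtrsim R^{-r}|Y| .
\]
Also $Q(b-b^\col)\ge\frac12Q(b)-\|b^\col\|_2^2$ and $\mathbb E\|b^\col\|_2^2\le[G:G^0]$. So $a=\frac12(b-b^\col)$ works for some choice of signs.
\end{proof}

\section{A spectral bound without exceptional locus}\label{sec:spectral}

\subsection{Symmetrizing without cancellation}
The average of a polynomial over $W$ may vanish where the polynomial is large. We avoid this by using all the elementary symmetric functions of its $W$-translates.

\begin{lemma}\label{lem:sym}
Let $h\in\C[\Lambda]$ satisfy $|h|\le1$ on $\hat\Lambda$. There are $P_1,\dots,P_{|W|}\in\C[\Lambda]^W$ of degree at most $|W|\deg h$, with $|P_i|\lesssim1$ on $\hat\Lambda$ and $\|P_i\|_{L^2(\hat\Lambda)}\lesssim\|h\|_{L^2(\hat\Lambda)}$, such that
\[
\sum_i|P_i(s)|\ge\min(1,|h(s)|)^{|W|}\qquad\text{for all }s\in\Hom(\Lambda,\C^\times).
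\]
\end{lemma}

\begin{proof}
Define $P_i$ by $\prod_{w\in W}(X-h(ws))=X^{|W|}+\sum_{i\geq1}P_i(s)X^{|W|-i}$. On $\hat\Lambda$ we have $|P_i(s)|\le2^{|W|}\max_w|h(ws)|$, which gives the upper bounds. If $h(s)\ne0$, substituting $X=h(s)$ gives $1\le\sum_i|P_i(s)|\,|h(s)|^{-i}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:spectral}}
Let $e_1,\dots,e_r$ be a basis of $\Lambda$. Put $\ell=\max|e_i|$ and $m=\lceil R/(4r\ell|W|)\rceil$. For each choice of signs $\epsilon_i$ and $8m$th roots of unity $\zeta_i$, put
\[
h(s)=\prod_{i=1}^r\frac1m\sum_{k=0}^{m-1}\big(\zeta_i\,s(e_i)^{\epsilon_i}\big)^k,\qquad h'(t)=h(t\xi^{-1}).
\]
There are $O(R^r)$ choices. Both polynomials have degree at most $R/(4|W|)$, are bounded by $1$ on $\hat\Lambda$, and have $L^2$-norm $m^{-r/2}$. Our family consists of all pairs $(P_i,P'_{i'})$ which Lemma \ref{lem:sym} attaches to these $h$ and $h'$.

Let $(s,t)$ be $(\xi,R)$-close, with $t=s\xi e^\varepsilon$. Choose $\epsilon_i$ and $\zeta_i$ so that $x_i=\zeta_is(e_i)^{\epsilon_i}$ satisfies $|x_i|\ge1$ and $|\arg x_i|\le\pi/(8m)$. For $k<m$ we have $|k\varepsilon(e_i)|\le1/4$. So $x_i^k$ and $x_i^ke^{\pm k\varepsilon(e_i)}$ have real part at least $e^{-1/4}\cos(\pi/8+1/4)>1/2$. Hence $|h(s)|$ and $|h'(t)|$ are at least $2^{-r}$, and Lemma \ref{lem:sym} gives the lower bound. \qed

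\subsection{Proof of Proposition \ref{prop:color}}
Fix $w$ such that $ws=\chi s$ has a solution. It suffices to count the $\nu_j$ represented by a solution. Choose $\lambda_1,\dots,\lambda_{r_0}\in\Lambda$ such that the vectors $e_i'=w^{-1}\lambda_i-\lambda_i$ are linearly independent. Every solution has $s(e'_i)=\chi(\lambda_i)$. Thus
\[
h(s)=\prod_{i=1}^{r_0}\frac1m\sum_{k=0}^{m-1}\big(s(e_i')/\chi(\lambda_i)\big)^k
\]
equals $1$ at every solution, and $\|h\|_{L^2(\hat\Lambda)}^2=m^{-r_0}$. Choose $m\asymp R$ with $\deg h\le R/(2|W|)$. Let $f_i$ be the inverse Satake transforms of the polynomials given by Lemma \ref{lem:sym}. For $y=\Gamma gK\notin Y_{\le R}$, the diagonal entry of $\rho(f_i^**f_i)$ at $y$ is
\[
\sum_j|\hat f_i(\nu_j)|^2|\psi_j(y)|^2=\sum_{\gamma\in\Gamma}(f_i^**f_i)(g^{-1}\gamma g)=\|f_i\|_2^2\lesssim R^{-r_0}.
\]
So the sum of $|\psi_j(y)|^2$ over the indices being counted is $O(R^{-r_0})$. For $y\in Y_{\le R}$ it is at most $1$. Now sum over $y$. \qed

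\section{The Hilbert--Schmidt norm as an integral over $G$}\label{sec:trace}

\begin{proof}[Proof of Proposition \ref{prop:trace}]
Put $\mathsf k=f^**f$ and $\mathsf k'=f'*f'^*=f'^**f'$. Both are supported in $\{|g|\le R/2\}$. The operator $\rho(\mathsf k)$ on $L^2(\Gamma\backslash G)$ has kernel $\sum_\gamma\mathsf k(g^{-1}\gamma g')$. Unfolding this kernel gives
\begin{align*}
\|\rho(f)b\rho(f')\|_{\mathrm{HS}}^2&=\Tr\big(\bar b\,\rho(\mathsf k)\,b\,\rho(\mathsf k')\big)\\
&=\int_{\Gamma\backslash G}\int_G\overline{b(g)}\,\mathsf k(h)\,b(gh)\sum_{\gamma\in\Gamma}\mathsf k'(h^{-1}g^{-1}\gamma g)\,dh\,dg .
\end{align*}
In a non-zero term we have $b(g)\ne0$ and $|g^{-1}\gamma g|\le R$, so $\gamma=1$. Therefore
\begin{equation}\label{eq:trace}
\|\rho(f)b\rho(f')\|_{\mathrm{HS}}^2=\int_G\mathsf k(h)\,\mathsf k'(h^{-1})\,\langle b,\rho(h)b\rangle\,dh .
\end{equation}
The $G^+$-invariant vectors form a subrepresentation, so (T) gives
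\[
|\langle b,\rho(h)b\rangle|\le Ce^{-\kappa|h|}\|b\|_2^2+\|b^\col\|_2^2 .
\]
By (H), the first term contributes at most
\[
C\|f\|_2^2\|f'\|_2^2\|b\|_2^2\int_G\varphi_0(h)^2e^{-\kappa|h|}\,dh
\]
to \eqref{eq:trace}, and this integral converges. The second term contributes at most $\|\mathsf k\|_2\|\mathsf k'\|_2\|b^\col\|_2^2$.
\end{proof}

\section{Poisson integrals along walls}\label{sec:poisson}

In this section and the next, $\Gamma<G^0$ and $X^0=\Gamma\backslash G^0$ carries its invariant \emph{probability} measure.

\subsection{Poisson integrals}
Let $f\in L^2(X^0)$ be invariant under $K\cap\bar P$, with $\|f\|_2\le1$. For $g\in G$ put $f^g=\rho(k)f$, where $k\in K$ is such that $g\in k\bar P$. This is well defined and depends only on $g\bar P$. Moreover $f^{kg}=\rho(k)f^g$ for $k\in K$. For $\eta\in\Lambda^0$ define
\[
A_\eta f=\int_Kf^{z_\eta k}\,dk .
\]
This is an average of $K$-translates of $f$, so $A_\eta$ does not increase $L^p$-norms. The function $A_\eta f$ is invariant under $K\cap z_\eta Kz_\eta^{-1}$.

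Almost every $k\in K$ lies in $n\bar P$ for a unique $n\in U$. Let $\sigma$ be the distribution of $n$. It is a probability measure on $U$, left invariant under $U\cap K$, and
\begin{equation}\label{eq:bigcell}
A_\eta f=\int_Uf^{z_\eta n}\,d\sigma(n)=\int_Uf^{z_\eta nz_\eta^{-1}}\,d\sigma(n).
\end{equation}

Let $f_j$ be the average of $f$ over $K_j$. As $K_j$ is normal in $K$, this averaging commutes with $\rho(K)$. So $f_j$ is again invariant under $K\cap\bar P$, and
\begin{equation}\label{eq:level}
A_\eta f=A_\eta f_j\qquad\text{if }|\eta|\le j .
\end{equation}

\begin{lemma}\label{lem:compare}
If $|\eta|\le j'$ and $\dep(\eta)\ge C_1(1+2j)$, then
\[
\|A_\eta f-f_j\|_2\le\|f_{j'}-f_j\|_2+2\sigma\{n:|n|>j\}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:level}, $A_\eta f=A_\eta(f_{j'}-f_j)+A_\eta f_j$. Apply \eqref{eq:bigcell} to $f_j$. By Lemma \ref{lem:contract} the integrand equals $f_j$ when $|n|\le j$.
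\end{proof}

\subsection{A square function estimate}
For each $\alpha\in\Delta$ fix $z\in S\cap G^0$ which is killed by $\alpha$ and whose class $\tau=\tau_\alpha\in\Lambda^0$ has $\beta(\tau)\ge1$ for all other $\beta\in\Delta$. Since $r\ge2$, we have $\tau\ne0$. Write $U=V\rtimes U_\alpha$, where the root group $U_\alpha$ commutes with $z$ and $V$ is generated by the remaining positive root groups.

\begin{lemma}\label{lem:square}
For all $\eta\in\Lambda^0\cap\Lambda^+$,
\[
\sum_{t\ge0}\|A_{\eta+(t+1)\tau}f-A_{\eta+t\tau}f\|_2^2\lesssim1 .
\]
\end{lemma}

\begin{proof}
Put $g_t=z_\eta z^t$ and $V_t=g_t(V\cap K)g_t^{-1}$ for $t\geq0$. By \eqref{eq:dominant} the $V_t$ form a decreasing sequence of subgroups of $K$. So the orthogonal projections $\Pi_t$ onto the $V_t$-invariant functions increase with $t$. By \eqref{eq:bigcell} and the invariance of $\sigma$,
\[
A_{\eta+t\tau}f=\int_Ub_t(n)\,d\sigma(n),\qquad\text{where }b_t(n)=\int_{V\cap K}f^{g_tv'n}\,dv' .
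\]
Fix $n=vn_\alpha$ with $v\in V$ and $n_\alpha\in U_\alpha$, and put $h=f^{z_\eta n_\alpha}$. Let $m=m(n)\ge1$ be the least integer such that
\[
z^mvz^{-m}\in K\qquad\text{and}\qquad vz^m(V\cap K)z^{-m}v^{-1}\subset K .
\]
Let $t\ge m$ and $v_t=g_tvg_t^{-1}$. Then $v_t\in V_{t-m}$ and $v_tV_{t+m}v_t^{-1}\subset V_t$. Consequently
\[
\Pi_t\rho(v_t)\Pi_{t-m}=\Pi_{t-m},\qquad\Pi_t\rho(v_t)=\Pi_t\rho(v_t)\Pi_{t+m}.
\]
Since $g_tv'n=(g_tv'g_t^{-1})\,v_t\,z_\eta n_\alpha z^t$, we have $b_t(n)=\Pi_t\rho(v_t)h$. It follows that both $b_t(n)$ and $b_{t+1}(n)$ lie within $\|(\Pi_{t+m+1}-\Pi_{t-m})h\|_2$ of $\Pi_{t-m}h$. The vectors $(\Pi_{i+1}-\Pi_i)h$ are orthogonal. Bounding the terms with $t<m$ trivially, we get
\[
\sum_{t\ge0}\|b_{t+1}(n)-b_t(n)\|_2^2\le4m+4(2m+1)\le16\,m(n).
\]
By Jensen's inequality it remains to show that $\int m\,d\sigma<\infty$.

As in the proof of Lemma \ref{lem:contract}, $\|z^mv'z^{-m}-1\|\le q^{-m}\|v'-1\|$ for all $v'\in V$. So $m(n)$ is finite, and
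\[
m(n)\lesssim1+\log\|v\|+\log\|v^{-1}\| .
\]
If $k\in n\bar P$, the entries of $v^{\pm1}$ are rational functions of $k$. It therefore suffices to know that $\log|\phi|$ is integrable on $K$ for each non-zero regular function $\phi$ on the algebraic group. By Weierstrass preparation, $\phi$ is locally a unit times a monic polynomial in one suitably chosen coordinate. The claim then follows from the local integrability of $\log|x|$ on $F$.
\end{proof}

\section{Loops in apartments}\label{sec:loops}

We now prove Proposition \ref{prop:loops}. Property (T) will give bounded, almost harmonic functions on large balls in $Y^0$ which vary by a definite amount near the center. On the other hand, frequent loops force their boundary values to be almost invariant under every simple reflection, and hence almost constant.

We may assume that $p=p(\lambda)>0$ and that $|Y^0|$ is large. Since $G^0=G^+Z_0$, a $Z_0$-invariant function of mean zero on $X^0\subset\Gamma\backslash G$ is orthogonal to all $G^+$-invariant functions. So (T) applies to it when it is $K$-finite. Fix $\eta_0\in\Lambda^0$, independent of $\Gamma$, such that
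\begin{equation}\label{eq:gap}
|\langle v,\rho(z_{\eta_0})v\rangle|\le\tfrac12\|v\|_2^2\qquad\text{for $K$-invariant $v$ of mean zero.}
\end{equation}

\subsection{Almost harmonic functions}
Fix a basis $e_1,\dots,e_r$ of $\Lambda^0$. Fix $\omega_0\in\Lambda^0$ so deep in $\Lambda^+$ that, for every integer $B\ge1$, all elements $\omega$ of the box
\[
D=B\omega_0+\Big\{\sum c_ie_i:c_i\in\mathbb Z,\ 0\le c_i<B\Big\}
\]
satisfy $\dep(\omega)\ge B$. For $y=xK\in Y^0$, let $\theta_y$ be the distribution of $xkz_\omega K$, where $k\in K$ and $\omega\in D$ are uniformly random. It is supported within distance $O(B)$ of $y$. We take $B=\lfloor c_1\log|Y^0|\rfloor$, with the constant $c_1>0$ so small that the support of each $\theta_y$ meets that of $\theta_{y'}$ for at most half of all $y'$.

\begin{lemma}\label{lem:gradient}
There are functions $\phi_y:Y^0\to[-1,1]$, for $y\in Y^0$, such that the functions
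\[
u_\eta(x)=\int\phi_{xK}\,d\theta_{xz_\eta K}\qquad(x\in X^0,\ \eta\in\Lambda^0)
\]
satisfy $\|u_{\eta_0}-u_0\|_1\ge1/(2N_{\eta_0})$.
\end{lemma}

\begin{proof}
Let $\Phi(y)=\sqrt{\theta_y}$, a unit vector in $\ell^2(Y^0)$, and let $\bar\Phi$ be its mean over $y$. Then $\|\bar\Phi\|^2$ is the mean of $\langle\Phi(y),\Phi(y')\rangle$, which is at most $1/2$. Use $|s-t|\ge(\sqrt s-\sqrt t)^2$, and apply \eqref{eq:gap} to each coordinate of $\Phi-\bar\Phi$. This gives
\[
\int\|\theta_{xz_{\eta_0}K}-\theta_{xK}\|_{\ell^1}\,dx\ge\int\|\Phi(xz_{\eta_0}K)-\Phi(xK)\|^2\,dx\ge1-\|\bar\Phi\|^2\ge\tfrac12 .
\]
As $x$ runs over the fiber above $y$, the point $xz_{\eta_0}K$ takes each of its values with probability at least $1/N_{\eta_0}$. Let $y^*$ be a value maximizing $\|\theta_{y^*}-\theta_y\|_{\ell^1}$, and let $\phi_y$ be the sign of $\theta_{y^*}-\theta_y$. The mean of $|u_{\eta_0}-u_0|$ over the fiber is then at least $\|\theta_{y^*}-\theta_y\|_{\ell^1}/N_{\eta_0}$. Now average over $y$.
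\end{proof}

With these $\phi_y$, put
\[
f(x)=\frac1{|D|}\sum_{\omega\in D}\phi_{xK}(xz_\omega K).
\]
Then $|f|\le1$, and $f$ is invariant under $K\cap\bar P$ by \eqref{eq:dominant}. So Section \ref{sec:poisson} applies to $f$.

\begin{lemma}\label{lem:approx}
For all $\eta\in\Lambda^0$ we have $\|u_\eta-A_\eta f\|_\infty\lesssim(1+|\eta|)/B$.
\end{lemma}

\begin{proof}
Both functions are bounded by $1$, so we may assume $B\ge C_1(1+2|\eta|)$. For $k\in K$ write $z_\eta k=k'z_\zeta\bar n$ with $k'\in K$, $\zeta\in\Lambda^0$ and $\bar n\in\bar U$. Then $|\zeta|\le|\eta|$ and $|\bar n|\le2|\eta|$. By Lemma \ref{lem:contract}, $\bar nz_\omega K=z_\omega K$ for $\omega\in D$. Since $xk'K=xK$, we obtain
\[
\frac1{|D|}\sum_{\omega\in D}\phi_{xK}(xz_\eta kz_\omega K)=\frac1{|D|}\sum_{\omega\in D+\zeta}\phi_{xK}(xk'z_\omega K)=f(xk')+O(|\eta|/B).
\]
Here $f(xk')=f^{z_\eta k}(x)$. Now integrate over $k$.
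\end{proof}

\subsection{Using loops to move away from a wall}
Put $M=\lceil M_0(1+|\lambda|)N_\lambda/p\rceil$, where $M_0$ is a sufficiently large constant. The implied constants below do not depend on $M_0$.

\begin{lemma}\label{lem:wall}
Let $L\ge M$ be an integer with $L^{15}\le B$, and let $\alpha\in\Delta$. There are $\eta,\eta'\in\Lambda^0$ with
\[
\alpha(\eta)=0,\qquad\dep(\eta')\gtrsim L,\qquad|\eta'|\lesssim L^{10},\qquad\|A_{\eta'}f-A_\eta f\|_1\lesssim1/L .
\]
\end{lemma}

\begin{proof}
The quantities $p(\lambda)$, $N_\lambda$ and $|\lambda|$ are $W$-invariant. Since $G$ is simple, $W\lambda$ spans $\Lambda\otimes\mathbb R$. We may therefore assume that $\alpha(\lambda)>0$, and then $\alpha(\lambda)\gtrsim1$. Let $z$ and $\tau$ be as in Lemma \ref{lem:square}, and put $T=L^{10}$ and $T'=L^3$.

The set $\mathcal E=\{x:xz_\lambda K=xK\}$ has measure $p$. It is invariant under $K\cap z_\lambda Kz_\lambda^{-1}$, which contains $Z_0$ and has index $N_\lambda$ in $K$. Apply (T) to $\mathbf 1_{\mathcal E}-p$, recalling that $\tau\ne0$. For every $\zeta\in\Lambda^0$ we find that the function
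\[
x\longmapsto\sum_{0\le s<T'}\mathbf 1_{\mathcal E}(xz_\zeta z^s)
\]
has mean $pT'$ and variance $O(N_\lambda pT')$. By Chebyshev's inequality, it vanishes with probability $O(N_\lambda/(pT'))=O(L^{-2})$.

Put $d_\zeta=u_{\zeta+\lambda}-u_\zeta$, so that $|d_\zeta|\le2$. If $xz_\zeta z^s\in\mathcal E$, then $xz_{\zeta+s\tau+\lambda}K=xz_{\zeta+s\tau}K$, and hence $d_{\zeta+s\tau}(x)=0$. Telescoping up to such an $s$ gives
\begin{equation}\label{eq:telescope}
\|d_\zeta\|_1\le\sum_{0\le s<T'}\|d_{\zeta+(s+1)\tau}-d_{\zeta+s\tau}\|_1+O(L^{-2}).
\end{equation}

We use this for $\zeta=t\tau+i\lambda$ with $T\le t<2T$ and $0\le i<L$. As $|\lambda|\le L$, all lattice points which then occur lie in $\Lambda^+$ and have length $O(T)$. By Lemma \ref{lem:approx}, replacing each $u$ in \eqref{eq:telescope} by the corresponding Poisson integral of $f$ costs $O(T/B)$ per term. By Lemma \ref{lem:square} and the Cauchy--Schwarz inequality, each resulting term has average $O(T^{-1/2})$ over $t$. Summing over $s$ and $i$, we get
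\[
\frac1T\sum_{T\le t<2T}\|u_{t\tau+L\lambda}-u_{t\tau}\|_1\lesssim L\Big(\frac{T'}{T^{1/2}}+\frac{T'T}{B}+\frac1{L^2}\Big)\lesssim\frac1L .
\]
Choose $t$ for which the summand is smallest, and put $\eta=t\tau$ and $\eta'=t\tau+L\lambda$. Then $\alpha(\eta')\gtrsim L$, and $\beta(\eta')\ge T-O(L^2)$ for the other simple roots $\beta$. One more application of Lemma \ref{lem:approx} finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:loops}}
Put $\delta=1/(100|W|N_{\eta_0})$, $I=\lceil\delta^{-2}\rceil$, and $j_i=M^{22^i}$ for $0\le i\le I$. We claim that
\begin{equation}\label{eq:claim}
B<j_I^2 .
\end{equation}
Since $I$ is a constant, this says that $M\gtrsim(\log|Y^0|)^c$, which is the proposition.

Suppose that \eqref{eq:claim} fails. The functions $f_{j_{i+1}}-f_{j_i}$ are orthogonal, so $\|f_{j_{i+1}}-f_{j_i}\|_2\le\delta$ for some $i<I$. Put $j=j_i$ and $L=j^2$. Then $j_{i+1}=L^{11}$ and $B\ge L^{22}$.

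Let $\alpha\in\Delta$, and take $\eta,\eta'$ from Lemma \ref{lem:wall}. Since $j\ge M_0$ is large, we have
\[
|\eta'|\le j_{i+1},\quad\dep(\eta')\ge C_1(1+2j),\quad2\sigma\{|n|>j\}\le\delta,\quad\|A_{\eta'}f-A_\eta f\|_1\le\delta .
\]
So Lemma \ref{lem:compare}, applied to $\eta'$, gives $\|A_\eta f-f_j\|_1\le3\delta$. As $\alpha(\eta)=0$, the element $s_\alpha$ lies in $K\cap z_\eta Kz_\eta^{-1}$ and fixes $A_\eta f$. Hence
\[
\|\rho(s_\alpha)f_j-f_j\|_1\le6\delta\qquad\text{for every }\alpha\in\Delta .
\]

The longest element of $W$ conjugates $\bar U\cap K$ to $U\cap K$. So by \eqref{eq:decomp}, every $k\in K$ is a product of elements of $K\cap\bar P$, which fix $f_j$, and at most $3|W|$ factors $s_\alpha^{\pm1}$. Thus $\|\rho(k)f_j-f_j\|_1\le18|W|\delta$ for all $k\in K$.

By \eqref{eq:level}, both $A_{\eta_0}f$ and $A_0f$ are averages of $K$-translates of $f_j$. With Lemma \ref{lem:approx} we conclude that
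\[
\|u_{\eta_0}-u_0\|_1\le36|W|\delta+O(1/B)<50|W|\delta=\frac1{2N_{\eta_0}} .
\]
This contradicts Lemma \ref{lem:gradient}. \qed

\section{Quantum ergodicity for locally symmetric spaces of every type}\label{sec:real}

We change notation. Let $G=G_1\times G_2$ be a product of connected non-compact centerless simple real Lie groups, where $G_1$ is simple of real rank $r\ge1$ and $G_2$ may be trivial. Let $K=K_1\times K_2$ be a maximal compact subgroup and $\mathfrak a=\mathfrak a_1\oplus\mathfrak a_2$ a Cartan subspace. Let $\Gamma$ be a torsion-free cocompact lattice and $Y=\Gamma\backslash G/K$. Let $\{\psi_j\}$ be an orthonormal basis of joint eigenfunctions of the invariant differential operators, with parameters $\nu_j\in\mathfrak a_\C^*/W$. Tempered parameters are taken to be real.

We assume uniform discreteness and a spectral gap for $G_1$, in the following form: there are $R_0,C_0,\kappa>0$ such that $Y_{\le R_0}=\emptyset$ and
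\begin{equation}\label{eq:realgap}
|\langle v,\rho(g)v'\rangle|\le C_0e^{-\kappa|g|}\|v\|_2\|v'\|_2\qquad(g\in G_1)
\end{equation}
for all $K_1$-invariant $v,v'\in L^2(\Gamma\backslash G)$ of mean zero. A uniform spectral gap for $G_1$ gives \eqref{eq:realgap} with uniform constants \cite[Ch.~5]{GN10}.

\begin{theorem}\label{thm:real}
Let $\Theta\subset\mathfrak a_\C^*/W$ be bounded. There is $C=C(G,\Theta,R_0,C_0,\kappa)$ such that, for all $R\ge2$ and all $a\in L^\infty(Y)$ of mean zero,
\[
\sum_{\nu_j\in\Theta}|\langle\psi_j,a\psi_j\rangle|^2\le C\Big(\frac{\|a\|_2^2}{R^r}+\int_{Y_{\le R}}|a|^2\Big).
\]
\end{theorem}

\begin{proof}
Implied constants may now depend on the same data as $C$. Denote the left side by $Q(a)$. Using approximate identities, choose smooth bi-$K_i$-invariant functions $\phi_i$ on $G_i$, supported in $\{|g|\le\min(R_0,1)/16\}$, such that the spherical transform of $\phi=\phi_1\otimes\phi_2$ has modulus at least $1$ on $\Theta$. The kernel of $\rho(\phi^**\phi)$ equals $\|\phi\|_2^2$ on the diagonal. Hence $\sum_{\nu_j\in\Theta}|\psi_j|^2\le\|\phi\|_2^2$, and $Q(b)\lesssim\|b\|_2^2$ for every $b$.

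Let $\Lambda\subset\mathfrak a_1$ be the coroot lattice, and put $s_\nu=e^{i\nu}|_\Lambda$. The proof of Proposition \ref{prop:spectral} applies to any Euclidean lattice with a finite group of isometries. Apply it to $\Lambda$ and the Weyl group of $G_1$, with $\xi=1$ and with $R/2$ in place of $R$.

Let $P$ be one of the resulting polynomials. By the spherical Paley--Wiener theorem \cite[Ch.~IV, \S7]{Hel00}, $\hat\phi_1(\nu)P(s_\nu)$ is the transform of a smooth bi-$K_1$-invariant function $f_1$ supported in $\{|g|\le R/8+1/16\}$. Thus $f=f_1\otimes\phi_2$ is supported in $\{|g|\le R/4\}$, and $|\hat f(\nu)|\ge|P(s_\nu)|$ on $\Theta$. The Plancherel density grows polynomially and $\hat\phi_1$ decays rapidly. Summing over the periods of $\nu\mapsto s_\nu$ therefore gives
\[
\|f_1\|_2+\|f_1^**f_1\|_2\lesssim\|P\|_{L^2(\hat\Lambda)}\lesssim R^{-r/2}.
\]

Write $a=b+b'$ as in Section \ref{sec:pfmain}. The projection of $b$ to the constants has norm at most $\|b'\|_2$. As $G_2$ commutes with $K_1$, \eqref{eq:realgap} gives
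\[
|\langle b,\rho(h_1,h_2)b\rangle|\le C_0e^{-\kappa|h_1|}\|a\|_2^2+\|b'\|_2^2 .
\]
The identity \eqref{eq:trace} holds with the same proof, and (H) is valid for $G_1$ by \cite{CHH88} and Harish-Chandra's estimate for $\varphi_0$. The integral over $G_2$ in \eqref{eq:trace} contributes the constant $\|\phi_2^**\phi_2\|_2^2$. So, as in Section \ref{sec:trace}, each of our $O(R^r)$ pairs satisfies
\[
\|\rho(f)b\rho(f')\|_{\mathrm{HS}}^2\lesssim R^{-2r}\|a\|_2^2+R^{-r}\|b'\|_2^2 .
\]
This gives \eqref{eq:assemble}, and the theorem follows since $Q(b')\lesssim\|b'\|_2^2$.
\end{proof}

Along a uniformly discrete Benjamini--Schramm convergent sequence $Y_n$, a compact set of tempered parameters with non-empty interior eventually contains at least a constant times $\vol(Y_n)$ of the $\nu_j$, by the limit multiplicity theorem \cite{ABB17}. Divide Theorem \ref{thm:real} by $\vol(Y_n)$, and let $n$ and then $R$ tend to infinity. This proves \cite[Theorem 1.1]{BMMP26} for every root system and with no exceptional hyperplanes.

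\end{document}
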